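\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathbf D}
\newcommand{\G}{\mathbf G}
\newcommand{\met}{\mathbf m}
\newcommand{\ch}{\boldsymbol\chi}
\newcommand{\Egs}{E_{GS}}
\newcommand{\ff}{\mathfrak f}
\newcommand{\dd}{\mathfrak d}
\newcommand{\M}{\mathsf M}
\newcommand{\DD}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\rd}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\veps}{\varepsilon}
\newcommand{\pfstep}[1]{\vskip.4em\noindent{\bf #1.}}

\begin{document}
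\title{Soliton resolution at blow-up for the energy critical hyperbolic Yang--Mills equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider finite energy solutions of the $4+1$ dimensional hyperbolic Yang--Mills equation, of any size and without symmetry. Oh and Tataru proved that a solution which does not scatter bubbles off one soliton along one sequence of times. We show that at a finite time singularity all of the concentrating energy is carried by solitons. The energy near the light cone tends to zero, and outside a set of times of density zero the solution in the cone is asymptotically a finite sum of boosted harmonic connections, whose total rest mass converges. For global solutions the same decomposition holds in every time-like cone. For $SU(r)$ connections with energy below the topological minimum plus twice the ground state energy, no times need to be excluded.
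\end{abstract}
\maketitle

\section{Introduction}

The Dichotomy Theorem of Oh and Tataru \cite{OT4} says that a finite energy Yang--Mills wave in $\R^{1+4}$ either scatters or bubbles off a soliton. It extracts a single soliton and leaves the remaining energy unaccounted for. That energy might lie in necks between solitons, in a diffuse cloud, or in a thin shell along the light cone. Whether the last of these can occur is left open in \cite[Section~8]{OT4}.

Our first goal is to rule out such a shell at every finite time singularity. Our second goal is to rule out the other two possibilities at almost all times, and thus to prove soliton resolution at blow-up along those times. Finally, we remove the exceptional times below a threshold which depends on the topological class.

\subsection{The energy critical hyperbolic Yang--Mills equation}

Let $\G$ be a compact noncommutative Lie group, with a bi-invariant inner product on its Lie algebra $\mathfrak g$. On $(\R^{1+4},\met)$, $\met=\mathrm{diag}(-1,1,1,1,1)$, a connection $\D=\rd+[A,\cdot]$ with curvature $F$ solves the Yang--Mills equation if
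\begin{equation}\label{ym}
\D^\alpha F_{\alpha\beta}=0 .
\end{equation}
As in \cite{OT4}, finite energy solutions are limits of regular solutions, with $(A,\rd_tA)$ converging in $C_t(H^1_{loc}\times L^2_{loc})$ and $F$ in $C_tL^2$. For a $\mathfrak g$-valued $2$-form $G$ we put
\[
T_{\alpha\beta}[G]=2\la G_\alpha{}^\gamma,G_{\beta\gamma}\ra-\met_{\alpha\beta}\mathcal L[G],\qquad
\mathcal L[G]=\tfrac12\la G_{\alpha\beta},G^{\alpha\beta}\ra,\qquad |G|^2=T_{00}[G].
\]
The tensor $T=T[F]$ is divergence free. The energy $E=\int|F|^2dx$ is conserved, and so is the characteristic number $\ch=\int q\,dx$. Here $q\,dx=-\la f\wedge f\ra$, where $f$ is the spatial curvature, and $|q|\le|f|^2$.

The finite energy static solutions $Q$ are the \emph{harmonic} connections on $\R^4$. We write $\E(Q)$ for their energy, or \emph{rest mass}, and $\Egs$ for the least energy of a nonflat one. If $\E(Q)=|\ch(Q)|$ then $Q$ is an \emph{instanton}. A Lorentz boost with velocity $v$ turns $Q$ into a \emph{soliton}, whose curvature at time $0$ we denote by $F_{Q,v}$. The stress $T_{jk}$ of $Q$ is divergence free and integrable, so it has integral zero. Hence the soliton has energy-momentum $\E(Q)(1-|v|^2)^{-1/2}(1,v)$.

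\subsection{The main results}

We treat two scenarios together, and write $S_t=\{|x|<t\}$.
\begin{itemize}
\item \emph{Finite time}, $t_*=0$. The solution is defined on $(0,t_+]\times\R^4$. After a translation and a time reversal, this describes any point of the slice on which a solution blows up.
\item \emph{Infinite time}, $t_*=\infty$. The solution is defined on $[1,\infty)\times\R^4$.
\end{itemize}
A soliton of energy at most $E$ has speed at most $v_*=(1-\Egs^2/E^2)_+^{1/2}$.

\begin{theorem}[No null concentration]\label{t:null}
Let $A$ be a finite energy solution with $t_*=0$. Then for every $\gamma\in(v_*,1)$,
\[
\lim_{t\to0}\int_{\gamma t<|x|<t}|F(t,x)|^2\,dx=0 .
\]
\end{theorem}

A \emph{bubble decomposition} along $t_n\to t_*$ consists of $J\ge0$ nonflat harmonic connections $Q_j$, velocities $|v_j|\le v_*$, centers $x^j_n$, scales $r^j_n$ and measurable maps $O^j_n:\R^4\to\G$ such that
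\[
\frac{x_n^j}{t_n}\to v_j,\qquad \frac{r^j_n}{t_n}\to0,\qquad
\frac{r_n^i}{r_n^j}+\frac{r_n^j}{r_n^i}+\frac{|x^i_n-x^j_n|}{r^j_n}\to\infty\quad(i\ne j).
\]
We require that the spatial connection at time $t_n$, rescaled about $(x_n^j,r_n^j)$, converges to that of the $j$th soliton, locally in $H^1$ modulo gauge transformations, away from finitely many points. The remainder $R_n$ is defined by
\begin{equation}\label{dec}
F(t_n,x)=\sum_{j=1}^J Ad(O^j_n)\,\frac1{(r^j_n)^{2}}F_{Q_j,v_j}\Big(\frac{x-x^j_n}{r^j_n}\Big)+R_n(x).
\end{equation}

\begin{theorem}[Resolution Theorem]\label{t:res}
Let $A$ be a finite energy solution. There are a number $M\ge0$ and a set of times $\mathcal B$, with $|\mathcal B\cap[t,2t]|=o(t)$ as $t\to t_*$, for which the following holds. Every sequence $t_n\to t_*$ outside $\mathcal B$ has a subsequence with a bubble decomposition such that $\sum_j\E(Q_j)=M$ and:

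a) If $t_*=0$, then $\|R_n\|_{L^2(S_{t_n})}\to0$. In particular,
\[
\lim_{t\to0}\int_{S_t}|F|^2dx=\sum_{j=1}^J\frac{\E(Q_j)}{\sqrt{1-|v_j|^2}}.
\]

b) If $t_*=\infty$, then $\|R_n\|_{L^2(|x|<\gamma t_n)}\to0$ for every $\gamma<1$.
\end{theorem}

\begin{theorem}[Resolution at all times]\label{t:all}
Assume that either
\[
\text{\rm(i)}\ \ M<2\Egs,\qquad\text{or}\qquad\text{\rm(ii)}\ \ \G=SU(r)\ \text{ and }\ E<|\ch|+2\Egs .
\]
Then Theorem~\ref{t:res} holds with $\mathcal B=\emptyset$. In each decomposition the $Q_j$ are instantons whose characteristic numbers have the same sign.
\end{theorem}

For $\ch=0$, condition (ii) is the energy condition of the Threshold Theorem in \cite{OT4}, and the proof shows that $J=0$.

\begin{remark}
At a blow-up time, Theorem~\ref{t:res} shows that the limiting energy in each backward cone is either $0$ or at least $\Egs$. It is therefore positive for only finitely many tips. Near every other point the solution extends, by \eqref{ext1} below and the local theory of \cite{OT3}. Using \eqref{ext1} again near the tips, we see that in the temporal gauge the curvature outside these cones converges in $L^2(\R^4)$. Thus \eqref{dec} gives a decomposition on all of $\R^4$ into a regular part, solitons, and an error tending to zero in energy.
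\end{remark}

\begin{remark}
These results fall short of the full soliton resolution conjecture in three ways. We do not remove $\mathcal B$ for arbitrary energies. We do not describe the radiation near the light cone when $t_*=\infty$. Finally, the individual profiles and velocities may depend on the subsequence.
\end{remark}

\subsection{A brief history and broader context}

\emph{Yang--Mills.} The small energy problem was solved by Krieger and Tataru \cite{KT}, and the Threshold and Dichotomy Theorems are in \cite{OT4}. To our knowledge these are the strongest earlier results without symmetry. Examples of blow-up were constructed in \cite{KST,RR}.

\emph{Wave maps.} The strategy of \cite{OT4} goes back to Sterbenz and Tataru \cite{ST}. For maps into spheres, Grinis \cite{Gr} decomposed the time-like energy into solitons along one sequence of times. Duyckaerts, Jia, Kenig and Merle \cite{DJKM2} excluded null concentration for energies just above the ground state. In the equivariant case, resolution for all times is due to Jendrej and Lawrie \cite{JL}.

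\emph{The focusing wave equation.} Resolution along a sequence of times was proved in \cite{DJKM1}. For global solutions in three dimensions, Chen, Holmer and Shen \cite{CHS1} recently obtained resolution along a subsequence of any prescribed sequence. They also showed that profiles can depend on the subsequence \cite{CHS2}.

\emph{The method.} Null concentration is excluded in \cite{DJKM1,DJKM2} by channels of energy. No such estimate is available to us, and we proceed differently. Near the cone the solution has small energy in suitable Lorentz frames, so the small data theory applies locally. At high frequency, the energy-momentum tensor is then almost positive semidefinite and almost conserved. A convex multiplier shows that outgoing high frequency energy persists as we move away from the tip. This is incompatible with the finiteness of the energy at a fixed time.

Several tools are borrowed. The monotonicity formula is a variant of those in \cite{ST,OT4}, and convex multipliers go back to Morawetz. The flux across a frequency threshold is written as a commutator, as in \cite{CET}, and estimated by the angular and modulation decompositions of \cite{Tao}. The compactness theory of Palais--Smale sequences is due to Taubes \cite{Tau}, and our choice of scales follows \cite{MS}. The convergence of the mass rests on a Lyapunov function argument of Conley's type \cite{Con}. For the use of topological charge in thresholds, see \cite{LO,OT4}.

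\subsection{Notation and conventions}

Implicit constants may depend on $E$, on $\G$ and on fixed cutoffs. The letter $c$ denotes small positive constants. We write $\nabla$ for the spacetime gradient, $L^pL^r=L^p_tL^r_x$, and $u_k=P_ku$ for spatial Littlewood--Paley pieces. The operator $Q_j$ in Section~\ref{s:review} localizes $||\tau|-|\xi||$ to size $2^j$. We set
\[
y=\frac{|x|}t,\quad \rho=\sqrt{t^2-|x|^2},\quad L=\rd_t+\rd_r,\quad V=\rd_t+\frac xt\cdot\rd_x,\quad X=\frac t\rho V,\quad W=\iota_VF .
\]
In the null decomposition $(\alpha,\underline\alpha,\varrho,\sigma)$ of $G$ from \cite[Section~3]{OT4}, let
\[
\ff[G]=T[G](L,\rd_t)=|\alpha|^2+|\varrho|^2+|\sigma|^2,\qquad \dd[G]=\ff[G]+|1-y|\,|G|^2 .
\]
We omit the argument when $G=F$. Note that $|\iota_LG|^2\lesssim\ff[G]$ and
\begin{equation}\label{TV}
T[G](V,\rd_t)=(1-y)|G|^2+y\,\ff[G]=2\la\iota_VG,\iota_{\rd_t}G\ra_\met+\mathcal L[G].
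\end{equation}

\subsection{Structure of the present paper}

Section~\ref{s:review} states the results we quote, and Section~\ref{s:mon} contains the monotonicity formulas. Section~\ref{s:cpt} treats Palais--Smale sequences, and Section~\ref{s:time} applies this inside the cone. Section~\ref{s:flux} studies the high frequency energy of small solutions. Theorem~\ref{t:null} is proved in Section~\ref{s:null}, and the other two theorems in Section~\ref{s:proof}.

\section{An outline of the results used}\label{s:review}

\subsection{Harmonic and self-similar connections}

\begin{theorem}\label{t:ell}
a) \cite{U1}, \cite[Appendix~A]{OT4}. An $H^1$ connection with small $\|f\|_{L^2}$ on a ball in $\R^4$ has a Coulomb gauge with $\|a\|_{\dot H^1\cap L^4}\lesssim\|f\|_{L^2}$. On $\mathbb S^3$ the same holds with the $H^1$ norm.

b) \cite{U1,U2}. On a Riemannian four-manifold, harmonic $H^1_{loc}$ connections are smooth in a suitable gauge, and point singularities of finite energy are removable.

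c) \cite{GKS}, \cite[Section~1]{OT4}. A harmonic connection $Q$ on $\R^4$ which is not an instanton has $\E(Q)\ge2\Egs$. If $\G=SU(r)$, then $\E(Q)\ge|\ch(Q)|+2\Egs$.

d) \cite{FM}. A smooth harmonic connection on $\mathbb S^4$ has a $C^1$ neighborhood in which all harmonic connections have the same energy.
\end{theorem}

Part (d) is immediate from the \L ojasiewicz--Simon inequality. There are countably many bundles over $\mathbb S^4$, and each has a separable space of connections. By (b) and (d), the set $\Sigma$ of all finite sums $\sum\E(Q_j)$ is therefore countable.

\begin{theorem}[{\cite[Theorem~6.1]{OT4}}]\label{t:self}
A smooth finite energy solution in $\{|x|<t\}$ with $\iota_VF=0$ is flat.
\end{theorem}

\subsection{Small energy solutions}

\begin{definition}
A solution $A$ on $\R^{1+4}$ is \emph{controlled} if $\rd^jA_j=0$, $\|A\|_{L^\infty\dot H^1}\ll1$, and
\begin{gather*}
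\|\nabla P_kA_x\|_{L^\infty L^2}+2^{-\frac56k}\|\nabla P_kA_x\|_{L^2L^6}+\sup_j2^{\frac j2}\|Q_j\nabla P_kA_x\|_{L^2L^2}\le c_k,\\
2^{\frac k2}\|\nabla P_kA_0\|_{L^2L^2}\le c_k,
\end{gather*}
for a sequence with $\|c\|_{\ell^2}\lesssim1$ and $c_j\le2^{|j-k|/100}c_k$.
\end{definition}

\begin{theorem}[\cite{KT,OT3}]\label{t:small}
There is $\eps_0>0$ such that a solution with energy at most $\eps_0$ on $\{t_0\}\times B_r(x_0)$ is gauge equivalent, in the domain of dependence of $\{t_0\}\times B_{r/2}(x_0)$, to a controlled connection.
\end{theorem}

Indeed, the data extend from the smaller ball to small energy data on $\R^4$ by \cite[Theorem~1.16]{OT3}. The Coulomb gauge solution of \cite[Theorem~2]{KT} with these data obeys the $S^1$ and $Y^1$ bounds of that paper, which contain the norms above. (The central part of $A$, if any, is a free Maxwell field.) Local uniqueness up to gauge is \cite[Theorem~1.22]{OT3}.

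For a controlled connection we have
\[
\|A_k\|_{L^\infty L^2}\lesssim2^{-k}c_k,\qquad\|A_k\|_{L^2L^6}\lesssim2^{-k/6}c_k,\qquad\|A_k\|_{L^2L^\infty}\lesssim2^{k/2}c_k.
\]
For $A_0$ this uses the trace inequality in $t$. By Bernstein's inequality and the Littlewood--Paley trichotomy,
\begin{gather}
\|P_k[A,A]\|_{L^\infty L^2}+2^{\frac k2}\|P_k[A,A]\|_{L^2L^2}\lesssim c_k,\label{AA}\\
\|F_k\|_{L^\infty L^2}+2^{-\frac56k}\|F_k\|_{L^2L^6}+2^{-k}\|\nabla F_k\|_{L^\infty L^2}\lesssim c_k.\label{Fk}
\end{gather}
The term $\rd_tF_k$ is estimated using \eqref{ym} and the Bianchi identity.

Putting $A_{\le k}$ in $L^2L^\infty$ and the higher frequencies in $L^2L^6$, we also get $\|P_k[A,G]\|_{L^2L^2}\lesssim2^{k/2}\|G\|_{L^\infty L^2}$. Let $d$ and $\delta$ be the Minkowski differential and codifferential. Then for $\chi\in C_c^\infty$,
\begin{equation}\label{maxw}
\|d(\chi F)\|_{H^{-3/4}(\R^5)}+\|\delta(\chi F)\|_{H^{-3/4}(\R^5)}\lesssim_\chi\|F\|_{L^\infty L^2(\operatorname{supp}\chi)} .
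\end{equation}

\section{Monotonicity formulas}\label{s:mon}

The identities in this section are computed for regular solutions and extended by approximation.

\subsection{Energy fluxes}

The energy in $\{|x|<t-u\}$ is nondecreasing in $t$, with flux density $\ff$. So each such cone has total flux at most $E$. The flux $\mathcal F_{[t_1,t_2]}$ through $|x|=t$ tends to zero as $t_1,t_2\to t_*$.

Suppose that $t_*=0$. For $t\le t_1$, the energy in $\{t<|x|<t+r\}$ is at most the energy in $B_{t_1+r}$ at time $t_1$ minus $\lim_{t\to0}\int_{S_t}|F|^2$. Choosing first $t_1$ and then $r$ small gives
\begin{equation}\label{ext1}
\lim_{r\to0}\limsup_{t\to0}\int_{t<|x|<t+r}|F|^2dx=0 .
\end{equation}
Let $\psi(y)$ decrease linearly from $1$ at $y=1$ to $0$ at $y=5$, and be constant elsewhere. Then $\frac d{dt}\int\psi|F|^2dx=\frac1{4t}\int_{1<y<5}\dd\,dx$. Hence
\begin{equation}\label{ext2}
\omega(t_0):=\int_0^{t_0}\!\!\int_{1<y<5}\dd\,\frac{dx\,dt}t\le4E,\qquad \lim_{t_0\to0}\omega(t_0)=0 .
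\end{equation}

\subsection{The mass}

For $0\le\kappa\le1$ let $h_\kappa=(\rho^2+\kappa t^2)^{-1/2}$, and define
\[
m_\kappa(t)=\int_{S_t}T(th_\kappa V,\rd_t)\,dx,\quad m^+(t)=\int_{S_t}\frac{T(X,\rd_t)}{(1-y)^{1/4}}dx,\quad w(t)=\int_{S_t}|W|^2dx .
\]
We put $m=m_0$. A bar denotes the average over $[s,2s]$. By \eqref{TV} and the bound for the flux through each cone $|x|=t-u$,
\begin{equation}\label{mplus}
\overline{m^+}(s)\lesssim1,\qquad 0\le m-m_\kappa\lesssim\kappa^{1/4}m^+ .
\end{equation}
In particular $\overline m$ is bounded and continuous.

\begin{proposition}\label{p:mon}
For $0<\kappa\le1$ and $t_1\le t_2$,
\begin{equation}\label{mon}
m_\kappa(t_2)+c\int_{t_1}^{t_2}w\,\frac{dt}t\le m_\kappa(t_1)+C\kappa^{-\frac12}\mathcal F_{[t_1,t_2]}+C\kappa^{\frac12}\log\frac{t_2}{t_1}.
\end{equation}
\end{proposition}

\begin{proof}
Let $S=tV$, $h=h_\kappa$ and $Z=S+\frac12\kappa t\rd_t$. The gradient of $h$ is $h^3(S+\kappa t\rd_t)$, and $\operatorname{tr}T=-\mathcal L$. Therefore
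\[
\rd^\alpha(T_{\alpha\beta}hS^\beta)=2h^3\la\iota_SF,\iota_{S+\kappa t\rd_t}F\ra_\met=2h^3\big(|\iota_ZF|^2_\met-\tfrac14\kappa^2t^2|\iota_{\rd_t}F|^2\big).
\]
The form $\iota_ZF$ annihilates $Z$, and $-\met(Z,Z)\ge h^{-2}$. This gives $|\iota_ZF|_\met^2\gtrsim(ht)^{-2}|\iota_ZF|^2$, with the Euclidean norm on the right. Since $1\lesssim th\le\kappa^{-1/2}$, the divergence is at least $t^{-1}(c|W|^2-C\kappa^{1/2}|F|^2)$. On $|x|=t$ we have $hS=\kappa^{-1/2}L$. Integration over the truncated cone gives \eqref{mon}.
\end{proof}

We note two consequences. Take $\kappa=1/N$ and use $m_\kappa\lesssim\kappa^{-1/2}$. This yields
\begin{equation}\label{sqrtN}
\int_s^{e^Ns}w\,\frac{dt}t\lesssim\sqrt N\qquad(N\ge1).
\end{equation}
Next, averaging \eqref{mon} in $t_1\in[t/2,t]$ shows that $\limsup_{t\to t_*}m_\kappa(t)\lesssim1$ uniformly in $\kappa$. With $\kappa=1-\gamma$ and \eqref{TV} we get
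\begin{equation}\label{good}
\limsup_{t\to t_*}\int_{\gamma<y<1}\ff\,dx\lesssim(1-\gamma)^{1/2}\qquad(\tfrac12\le\gamma<1).
\end{equation}

\section{A compactness result}\label{s:cpt}

Let $g$ be a smooth metric on an open ball $\Omega\subset\R^4$. For $U\Subset\Omega$ and an $H^1_{loc}$ connection $a$, set
\[
\mathcal P(a;U)=\sup\Big\{\Big|\int\la f,d_a\phi\ra_g\,d\mathrm{vol}_g\Big|:\ \phi\in C^\infty_c(U),\ \|\D\phi\|_{L^2}\le1\Big\}.
\]
This quantity is invariant under gauge transformations and under rescaling. The next result is a local version of a theorem of Taubes \cite{Tau}. We include a proof of the form that we need.

\begin{proposition}\label{p:PS}
Let $\|f_n\|_{L^2(\Omega)}$ be bounded, and let $\mathcal P(a_n;U)\to0$ for all $U\Subset\Omega$. Then the following holds on a subsequence.

a) Away from a discrete set $Z$, $a_n$ converges, locally in $H^1$ modulo gauge transformations, to a smooth harmonic connection $a_\infty$ on $\Omega$.

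b) For each $v\in Z$ there are finitely many nonflat connections $a^j$ on $\R^4$, harmonic for the constant metric $g(v)$. They are limits, in the sense of (a), of rescalings of $a_n$ with centers tending to $v$ and scales tending to $0$. These parameters are pairwise orthogonal, as in the definition of a bubble decomposition.

c) The measures $|f_n|_g^2d\mathrm{vol}_g$ converge to $|f_\infty|^2_gd\mathrm{vol}_g$ plus an atom at each $v\in Z$, whose mass is the sum of the energies of the $a^j$.
\end{proposition}

\begin{proof}
By density we may take $a_n$ smooth. We allow smoothly convergent metrics $g_n\to g$, so that the hypotheses survive rescaling. Below, $\eps$ is a small constant, uniform on compact subsets of $\Omega$.

\pfstep{Step 1: Small energy}
On a ball with energy at most $\eps$, use the gauge of Theorem~\ref{t:ell}(a). On a subsequence $a_n\rightharpoonup a$ in $H^1$, and $a$ is harmonic. Let $b_n=a_n-a$, and test with $\phi=\chi^2b_n$. All terms containing $a$, $\rd a$ or $\rd\chi$ tend to zero, since $b_n\to0$ weakly in $H^1$ and strongly in $L^p$ for $p<4$. What remains is
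\[
\|d(\chi b_n)\|_{L^2}^2\lesssim\eps^{1/2}\|\chi b_n\|_{L^4}^2+o(1).
\]
As $\operatorname{div}(\chi b_n)\to0$ in $L^2$, we get $\chi b_n\to0$ in $H^1$.

Let $Z$ be the set of atoms of the limiting energy measure $\mu$. By the above, each atom has mass at least $\eps$. The transition maps between the local gauges are bounded in $W^{1,4}$. Their weak limits patch the local limits into a harmonic connection on $\Omega\setminus Z$. Theorem~\ref{t:ell}(b) now gives (a).

\pfstep{Step 2: Necks}
Suppose that an annulus $\{r<|x|<R\}\subset U$, with $R\ge16r$, has energy $e\le\eps$. Let $e'$ be the energy in its ends $\{r<|x|<4r\}$ and $\{R/2<|x|<R\}$. We claim that
\begin{equation}\label{neck}
e\lesssim e'+\mathcal P(a;U)^2 .
\end{equation}
Choose $r'\in[r,2r]$ with $r'\int_{|x|=r'}|f|^2\lesssim e$. Use the radial gauge, normalized on this sphere by Theorem~\ref{t:ell}(a) for $\mathbb S^3$. Extend the connection inwards by a cutoff multiple of its value on the sphere. The result is an $H^1$ connection on $B_R$ with energy $O(e)$. It has a gauge with $\|a\|_{\dot H^1\cap L^4}\lesssim e^{1/2}$.

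Now test with $\phi=\chi a$, where $\chi$ is supported in $\{2r<|x|<R\}$ and equals $1$ outside the ends. Since $d_aa=f+\frac12[a\wedge a]$, we obtain
\[
e-e'\lesssim e^{3/2}+(ee')^{1/2}+e^{1/2}\mathcal P(a;U).
\]
This proves \eqref{neck}.

\pfstep{Step 3: Induction on the mass}
Let $v$ be an atom of mass $\mathsf m$, and choose $\delta$ with $\mu(\overline B_{2\delta}(v))\le\mathsf m+\eps/4$. Let $r_n$ be the least radius of a ball $B_{r_n}(x_n)$, $x_n\in\overline B_\delta(v)$, with energy $\mathsf m-\eps/2$. Then $x_n\to v$, $r_n\to0$, and the energy in $\{r_n<|x-x_n|<\delta\}$ is eventually below $\eps$.

Rescale about $(x_n,r_n)$, and let $\mu'$ be the new limit measure. Apply \eqref{neck} on $\{Rr_n<|x-x_n|<\delta'\}$. Let $n\to\infty$, and then $R\to\infty$ and $\delta'\to0$. The energy of the ends tends to zero, because $\mu$ and $\mu'$ are finite. Hence $\mu'(\R^4)=\mathsf m$.

By the minimality of $r_n$, every atom of $\mu'$ has mass at most $\mathsf m-\eps/2$. Apply Step 1 to the rescaled sequence, and repeat the procedure at each of its atoms. This terminates after finitely many generations. The nonflat limits are the $a^j$, and (b) and (c) follow from the construction.
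\end{proof}

\section{Resolution in the time-like region}\label{s:time}

On $S_t$ we use the metric $g^{jk}=\delta^{jk}-x^jx^k/t^2$. It is conformal to the hyperbolic metric in the Klein model. Let $\mathcal P_\gamma(t)=\mathcal P(A_x(t);\{y<\gamma\})$. We call a sequence $t_n\to t_*$ \emph{resolving} if
\[
\mathcal P_\gamma(t_n)+\|W(t_n)\|_{L^2(y<\gamma)}\to0\qquad\text{for all }\gamma<1 .
\]

\subsection{Existence of resolving times}

\begin{proposition}\label{p:tension}
For all $\gamma<1$ and $\eta>0$,
\[
\int_s^{2s}\mathcal P_\gamma^2\,\frac{dt}t\le\eta+C_{\gamma,\eta}\int_{s/2}^{4s}w\,\frac{dt}t .
\]
\end{proposition}

\begin{proof}
We may take $s=1$.

\pfstep{Step 1: The tension field}
The functional in the definition of $\mathcal P_\gamma$ is, up to a constant, the pairing of $\phi$ with
\begin{equation}\label{tau1}
\tau^j=\D_k\big(\sqrt{\det g}\,g^{kl}g^{jm}F_{lm}\big).
\end{equation}
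In the coordinates $(\sigma,z)=(\log\rho,x/t)$, equation \eqref{ym} includes $\D^k_{\mathbb H^4}F_{kj}=\D_\sigma F_{\sigma j}+F_{\sigma j}$. Passing from $\sigma$ to $\log t$ adds smooth multiples of $\rd_\sigma=tV$ to the spatial coordinate fields. By the Bianchi identity, $\D_\sigma F_{kj}=\D_kF_{\sigma j}-\D_jF_{\sigma k}$. It follows that
\begin{equation}\label{tau2}
\tau=c_1\cdot\D_{t,x}W+c_2\cdot W,
\end{equation}
with coefficients which are smooth in the open cone.

\pfstep{Step 2: A local estimate}
Let $r_0>0$ be small depending on $\gamma$. Let $r(t,x)$ be the largest $r\le r_0$ such that $\{t\}\times B_r(x)$ has energy at most $\eps_0$. By the energy inequality, $r$ is positive and Lipschitz. Cover $\{1\le t\le2,\ y\le\gamma\}$ by spacetime balls of radius $r/100$, where $r$ is evaluated at the center, so that their $20$-fold dilates have bounded overlap. Rescale one of them to $B_1\subset\R^5$, and use Theorem~\ref{t:small} on $B_{20}$. For a fixed $\chi\in C_c^\infty(B_2)$ we claim that
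\begin{equation}\label{loc}
\|\chi\tau\|_{L^2H^{-1}}\le\eta\|F\|_{L^2(B_{20})}+C_\eta\|W\|_{L^2(B_{20})}.
\end{equation}

Suppose that this fails along a sequence. Let $N_n=\|F_n\|_{L^2(B_{20})}$ and $G_n=F_n/N_n$. By \eqref{tau1}, the left side is $O(N_n)$, so $\iota_{V_n}G_n\to0$ in $L^2$. We may assume that the rescaled coefficients and vector fields converge smoothly. The energy inequality bounds $G_n$ in $L^\infty L^2(B_3)$. By \eqref{maxw}, $dG_n$ and $\delta G_n$ are precompact in $H^{-1}_{loc}(B_3)$.

The system $(d,\delta,\iota_V)$ is elliptic. Indeed, if $\zeta\wedge G=0$ and $\iota_\zeta G=0$ with $G\neq0$, then $\zeta$ is null, so $\zeta(V)\ne0$. Then $\zeta(V)G=\zeta\wedge\iota_VG$ forces $\iota_VG\neq0$. Hence a subsequence of $G_n$ converges in $L^2_{loc}(B_3)$.

The $A_n$ are bounded in $L^\infty L^4$ and precompact in $L^2_{loc}$, so $[A_n,G_n]$ converges locally in $L^2L^{4/3}$ on a subsequence. By \eqref{tau1}, $\chi\tau_n/N_n$ converges strongly in $L^2H^{-1}$. By \eqref{tau2} its limit is zero. This contradiction proves \eqref{loc}.

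\pfstep{Step 3: Summation}
By Fubini's theorem, $|\{x:r(t,x)<\lambda\}|\lesssim\lambda^4$ for $\lambda<r_0$. So $1/r(t,\cdot)$ is bounded in $L^{4,\infty}$ on bounded sets. Kato's inequality and the embedding $\dot H^1\subset L^{4,2}$ give $\|\phi/r\|_{L^2}\lesssim\|\D\phi\|_{L^2}$. For a partition of unity $\chi_\nu$ adapted to our cover, this implies
\[
\sum_\nu\|\D(\chi_\nu\phi)\|_{L^2}^2\lesssim\|\D\phi\|_{L^2}^2 .
\]
In each controlled gauge, $\|\chi_\nu\phi\|_{\dot H^1}\lesssim\|\D(\chi_\nu\phi)\|_{L^2}$. Thus $\mathcal P_\gamma(t)^2$ is bounded by the sum of the squares of the local, scale invariant $H^{-1}$ norms of $\tau(t)$. Integrate in $t$, and sum the squares of \eqref{loc}.
\end{proof}

\begin{proposition}\label{p:dec}
Every resolving sequence has a subsequence with a bubble decomposition such that $\|R_n\|_{L^2(y<\gamma)}\to0$ for all $\gamma<1$.
\end{proposition}

\begin{proof}
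Rescale $t_n$ to $1$ and apply Proposition~\ref{p:PS} on the unit ball. The limit $a_\infty$ is harmonic on $\mathbb H^4$, and its curvature is in Euclidean $L^2$. Its pullback under $(t,x)\mapsto x/t$ is a smooth finite energy solution with $\iota_VF=0$. By Theorem~\ref{t:self} it is flat.

A connection which is harmonic for the constant metric $g(v)$ is the initial spatial connection of a soliton with velocity $v$. The electric field of that soliton is $-v^kf_{kj}$. Since $F_{0j}=W_j-x^kF_{kj}$ and $W\to0$, the whole curvature converges to $F_{Q,v}$ on each bubble. The energy bound now shows that there are finitely many bubbles, all with $|v|\le v_*$.

Exhaust the region of convergence of each bubble slowly, so that the regions belonging to different bubbles are disjoint. Define $O^j_n$ piecewise on the $j$th region by the local gauge transformations, and arbitrarily elsewhere. By Proposition~\ref{p:PS}(c), the energy in the rest of $\{y<\gamma\}$ tends to zero. This proves the claim.
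\end{proof}

\subsection{Convergence of the mass}

\begin{proposition}\label{p:mass}
As $s\to t_*$, the mass $\overline m(s)$ has a limit $M$, and $\int_s^{2s}w\,\frac{dt}t\to0$. There is a set $\mathcal B$ with $|\mathcal B\cap[s,2s]|=o(s)$ such that every sequence $t_n\to t_*$ outside $\mathcal B$ is resolving. Every decomposition given by Proposition~\ref{p:dec} has $\sum\E(Q_j)=M$. Moreover,
\begin{equation}\label{gap}
\lim_{t\to t_*}\int_{\gamma<y<\gamma'}|F|^2dx=0\qquad(v_*<\gamma<\gamma'<1).
\end{equation}
\end{proposition}

\begin{proof}
Average \eqref{mon}, and let first $s\to t_*$ and then $\kappa\to0$. By \eqref{mplus}, for each fixed $\Lambda$ and uniformly for $s\le s'\le\Lambda s$,
\begin{equation}\label{avmon}
\overline m(s')+c\int_{2s}^{\max(s',2s)}w\,\frac{dt}t\le\overline m(s)+o(1).
\end{equation}
We also use the following observation.

\smallskip
$(*)$ \emph{Let $t_n$ be resolving, with $m^+(t_n)$ bounded. If $\overline m(t_n/2)$ and $\overline m(t_n)$ both tend to $\mu$, then every decomposition along $t_n$ has $\sum\E(Q_j)=\mu$.}
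\smallskip

Indeed, \eqref{mon} places $m_\kappa(t_n)$ between $\overline{m_\kappa}(t_n)$ and $\overline{m_\kappa}(t_n/2)$, up to $O(\kappa^{1/2})+o(1)$. So $m(t_n)\to\mu$ by \eqref{mplus}. The bound for $m^+$ makes the region near $y=1$ negligible, and each soliton contributes its rest mass to $m$. This proves $(*)$.

Suppose that $\overline m$ has no limit. Since $\Sigma$ is countable, we can pick $\mu\notin\Sigma$ strictly between its lower and upper limits. By continuity there are $s_n<s_n'$ tending to $t_*$ with
\[
\overline m(s_n)=\mu,\qquad\overline m(s_n')\ge\mu+c,\qquad \overline m\ge\mu\ \text{ on }[s_n,s_n'].
\]
By \eqref{avmon}, $s_n'/s_n\to\infty$. For every $\Lambda$ we then have $\overline m\to\mu$ uniformly on $[s_n,\Lambda s_n]$, and $\int_{2s_n}^{\Lambda s_n}w\,\frac{dt}t\to0$. Proposition~\ref{p:tension}, \eqref{mplus} and Chebyshev's inequality provide a resolving sequence $t_n\in[8s_n,16s_n]$ with $m^+(t_n)$ bounded. Now $(*)$ gives $\mu\in\Sigma$, a contradiction.

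Thus $\overline m\to M$, and \eqref{avmon} gives the decay of $w$. The set $\mathcal B$ is obtained from Proposition~\ref{p:tension} by Chebyshev's inequality and a diagonal argument in $\gamma$.

For $\psi\in C_c(\R^4)$, the function $\int\psi(x/t)|F|^2dx$ is uniformly continuous in $\log t$. For smooth $\psi$ this follows from energy conservation, and in general by approximation. If $\psi$ is supported in $\{v_*<|x|<1\}$, this function tends to zero outside $\mathcal B$, hence for all times. This is \eqref{gap}.

Finally take $\psi=(1-|x|^2)_+^{1/2}$. Along a decomposition, the integral tends to $\sum\E(Q_j)$. Given $t_n$ and $\sigma>0$, there is a resolving sequence $t_n'\in[t_n,(1+\sigma)t_n]$ with $m^+(t_n')\lesssim\sigma^{-1}$. By $(*)$ the integral tends to $M$ along $t_n'$. Letting $\sigma\to0$, we see that it tends to $M$ along $t_n$.
\end{proof}

\section{High frequency energy of small solutions}\label{s:flux}

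Fix smooth radial functions $p,\tilde p\geq 0$ on $\R^5$, with $p^2+\tilde p^2=1$, $p=1$ for $|\zeta|\le\frac12$, and $p=0$ for $|\zeta|\ge1$. For $0<\ell\le1$ define the spacetime multipliers
\[
\M_\ell=p(\ell D_{t,x})=\varphi_\ell*{}\,,\qquad \mathsf R_\ell=\tilde p(\ell D_{t,x}),
\]
and let $\M_0$ be the identity. In this section $A$ is controlled in some fixed Lorentz frame, which need not be the frame defining $\M_\ell$. Spatial projections and mixed norms refer to the frame in which $A$ is controlled. For an open set $U$ we put
\[
\veps_K(U)=\sup_{k\ge K}\big\|2^{-k}|A_k|+2^{-2k}|F_k|\big\|_{L^\infty(U)}\lesssim1 .
\]

\subsection{The flux across a frequency threshold}

\begin{proposition}\label{p:tri}
Let $Y$ range over a bounded set of vector fields in $C_c^\infty(U)$, and let $2^{-k_0}\sim\ell$. Then
\begin{equation}\label{tri}
\Big|\iint Y^\beta\rd^\alpha T_{\alpha\beta}[\M_\ell F]\Big|\lesssim\ell+(\veps_{k_0/2}(U)+\ell)^c\,c_{k_0}^2 .
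\end{equation}
If the integral is restricted to any half-space $\{t<t_1\}$, it is $O(\ell+c_{k_0}^2)$.
\end{proposition}

\begin{proof}
\pfstep{Step 1: The commutator}
For any $2$-form $G$,
\[
\rd^\alpha T_{\alpha\beta}[G]=2\la\rd^\alpha G_{\alpha\gamma},G_\beta{}^\gamma\ra+\la(dG)_{\alpha\beta\gamma},G^{\alpha\gamma}\ra .
\]
Accordingly, define
\[
\N_\beta(a,G,G')=2\la[a^\alpha,G_{\alpha\gamma}],G'_\beta{}^\gamma\ra+\la[a_\alpha,G_{\beta\gamma}]+[a_\beta,G_{\gamma\alpha}]+[a_\gamma,G_{\alpha\beta}],G'^{\alpha\gamma}\ra .
\]
The invariance of the inner product gives $\N(a,G,G)=0$. Let $\tau_h$ denote translation by $h\in\R^5$. By \eqref{ym} and the Bianchi identity,
\begin{equation}\label{comm}
\rd^\alpha T_{\alpha\beta}[\M_\ell F]=-\int\varphi_\ell(h)\,\N_\beta(\tau_hA-A,\tau_hF,\M_\ell F)\,dh .
\end{equation}
The null structure we need is the following. If $\zeta$ is null and $a,b,b'$ are orthogonal to $\zeta$, then
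\begin{equation}\label{nullstr}
\N(a,\zeta\wedge b,\zeta\wedge b')=0 .
\end{equation}
Indeed, each term has two factors $\zeta$ and only one free index.

We split the three arguments in \eqref{comm} into frequencies $2^{k_1},2^{k_2},2^{k_3}$, where necessarily $k_3\le k_0+C$. Let $\lambda=2^k$ be the largest of these and $\mu$ the smallest. The terms with $k\le0$, and those in which one frequency is much larger than both others, add up to $O(\ell)$. This follows from Bernstein's inequality and the smoothness of $Y$. We discard them.

\pfstep{Step 2: Waves and elliptic terms}
For a function $u$ at frequency $2^j$, we use the following terms.
\begin{itemize}
\item It is \emph{bounded} if $\|u\|_{L^\infty L^2}+2^{-5j/6}\|u\|_{L^2L^6}\lesssim1$.
\item It is \emph{elliptic} if $\|u\|_{L^2L^2}\lesssim2^{-j/2}$.
\item It is a \emph{wave} if it is bounded, has Fourier support in $|\tau\mp|\xi||\le2^{j-10}$ for one sign, and obeys $\|Q_{\ge d}u\|_{L^2L^2}\lesssim d^{-1/2}$ for all $d>0$.
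\end{itemize}
Here $Q_{\ge d}=1-Q_{<d}$ is a smooth cutoff to $|\tau\mp|\xi||\gtrsim d$. For a wave we write $s=\pm|\xi|$ and $\omega=\xi/s$.

Let $A_j^\pm$ be the parts of $P_jA_x$ in the above neighborhoods of the two cones. Let $F_j^\pm$ be $dA^\pm_j$, with the time frequency replaced by $s$. Then $2^jA_j^\pm/c_j$ and $F^\pm_j/c_j$ are waves. The former is spatial and orthogonal to $\omega$. The latter has the form $(1,\omega)\wedge b$, with $b$ spatial and orthogonal to $\omega$. By the definition of controlled connections and \eqref{AA}, both
\[
\nabla(A_j-A_j^+-A_j^-)/c_j\qquad\text{and}\qquad(F_j-F_j^+-F^-_j)/c_j
\]
are elliptic. So the first argument in \eqref{comm} is a sum of waves and an elliptic term, multiplied by $\min(2^{-k_1},|h|)c_{k_1}$.

By telescoping and \eqref{Fk}, we only need to treat two kinds of terms: one elliptic factor with two bounded factors, and three waves. We claim that for such normalized factors
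\begin{equation}\label{dyad}
\Big|\iint Y^\beta\N_\beta\Big|\lesssim\mu^{1/6}\lambda^{5/6}.
\end{equation}
If the factor at frequency $\mu$ is elliptic, use $L^2L^3\times L^2L^6\times L^\infty L^2$. If another factor is elliptic, put the one at frequency $\mu$ in $L^2L^\infty$ and the remaining one in $L^\infty L^2$. This gives the better bound $\mu^{3/2}\lambda^{-1/2}$.

\pfstep{Step 3: Three waves}
Relabel the factors $u_1,u_2,u_3$ in increasing order of frequency. Using $Y\in L^2L^\infty$ and $u_1\in L^2L^\infty$ gives the bound $\mu^{3/2}$. This suffices if $\mu\lesssim\lambda^{1/2}$. Otherwise we truncate $Y$ to spacetime frequencies at most $\nu=\lambda^{1/100}$, with an error $O(\lambda^{-10})$.

Let $\sigma=s_1+s_2+s_3$. The Fourier supports force $|\sigma|\le|s_3|/2$, and
\begin{gather*}
\sigma(\sigma-2s_3)=s_1s_2|\omega_1-\omega_2|^2+O(\lambda\nu),\\
s_3(\omega_3-\omega_2)=-\sigma\omega_2-s_1(\omega_1-\omega_2)+O(\nu).
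\end{gather*}
Make a Whitney decomposition in $|\omega_1-\omega_2|\sim\theta$, stopping at $\theta_0=C(\nu/\mu)^{1/2}$. By these identities, all three directions lie in a cap of size $O(\theta)$. If $\theta>\theta_0$, then $|\sigma|\sim\mu\theta^2$, so one factor has modulation at least $d=c\mu\theta^2$.

On a cap with center $\omega_0$, replace $(1,\omega)$ by $(1,\omega_0)$ and project the polarizations onto $\omega_0^\perp$. By \eqref{nullstr} the leading term vanishes. What remains is $\theta$ times a sum of products in which each $u_i$ carries a sector multiplier with a bounded $L^1$ kernel. On a sector at frequency $\mu$, Bernstein's inequality from $L^2$ to $L^3$, or from $L^6$ to $L^\infty$, costs $\mu^{2/3}\theta^{1/2}$. In each case below two factors are estimated by way of $L^2_x$, and we sum over caps by Cauchy--Schwarz in these two factors at fixed time.
\begin{itemize}
\item For $Q_{\ge d}u_1\cdot u_2\cdot u_3$ we use $L^2L^3\times L^2L^6\times L^\infty L^2$. The bound is
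\[
\theta\, d^{-1/2}\mu^{2/3}\theta^{1/2}\lambda^{5/6}\sim\theta^{1/2}\mu^{1/6}\lambda^{5/6}.
\]
\item In the remaining terms we have $Q_{<d}u_1$, and $Q_{\ge d}$ on one other factor. On a $\theta$-sector at frequency $\mu$, the kernel of $Q_{<d}$ has $L^1_x$ norm $O(d\la dt\ra^{-2})$. So the supremum over caps of $Q_{<d}u_1$ is $O(\mu^{3/2}\theta^{1/2})$ in $L^2L^\infty$. Put the other factors in $L^2L^2$ and $L^\infty L^2$, where $Q_{<d}$ is bounded. The bound is $\theta^{1/2}\mu$.
\item For $\theta=\theta_0$ we use $Y,u_1\in L^2L^\infty$. The bound is $\theta_0^{3/2}\mu^{3/2}\lesssim\lambda^{-1/10}\mu$.
\end{itemize}
Summing over $\theta$ proves \eqref{dyad}.

\pfstep{Step 4: Summation}
After integration in $h$, the dyadic term is bounded by
\[
\min(2^{k-k_1},2^{k-k_0})(\mu/\lambda)^{1/6}c_{k_1}c_{k_2}c_{k_3}\lesssim2^{-\frac16\max_i|k_i-k_0|}c_{k_1}c_{k_2}c_{k_3}.
\]
To see the inequality when $k>k_0+C$, note that then $k_3$ is the smallest index and $k_1=k+O(1)$. The sum of these terms is $O(c_{k_0}^3)$.

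A factor $1_{t<t_1}$ only matters in Step 3. There we attach it to one of the waves. The product is a wave with the same polarization plus an elliptic term. This is because the part of $1_{t<t_1}$ at frequencies $\gtrsim d$ has $L^2_t$ norm $O(d^{-1/2})$. The last assertion of the proposition follows.

For \eqref{tri}, let $\veps=\veps_{k_0/2}(U)+\ell$ and $1\le N\le c\,k_0$. The terms with $\max|k_i-k_0|>N$ or $\theta<2^{-N}$ contribute $O(2^{-cN}c_{k_0}^3)$. The translations $|h|>\ell^{1/2}$ are negligible.

Each remaining term has one factor which is estimated in $L^2L^2$. At least one of the other two comes from a curvature argument. It is obtained from $F_j$ or $2^jA_j$ by a multiplier whose kernel decays rapidly at distances beyond $2^{CN}\ell$. So on the support of $Y$ it is pointwise $O(2^{CN}\ell^{-2}\veps)$. By interpolation, its $L^\infty L^3$ norm there is $O(2^{CN}\ell^{-2/3}\veps^{1/3}c_{k_0}^{2/3})$. Put the third factor in $L^2L^6$. These terms contribute $O(2^{CN}\veps^{1/3}c_{k_0}^{8/3})$. Taking $2^N\sim\veps^{-c}$ with $c$ small gives \eqref{tri}.
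\end{proof}

\subsection{Positivity}

We write $H\cdot T=H^{\alpha\beta}T_{\alpha\beta}$.

\begin{lemma}\label{l:pos}
Let $H$ be a symmetric tensor in $C^\infty_c$, and let $0\le\ell'\le\ell/2$.

a) With $G=\mathsf R_\ell\M_{\ell'}F$,
\[
\iint H\cdot\big(T[\M_{\ell'}F]-T[\M_\ell F]-T[G]\big)=O(\ell).
\]

b) Let $G=\mathsf R_\ell\M_{\ell'}F$ or $G=F-\M_\ell F$. If $H$ is positive semidefinite, or is a scalar function times $\met$, then $\iint H\cdot T[G]\ge-C\ell^{1/4}$.
\end{lemma}

\begin{proof}
We may replace $F$ by $\chi F$, where $\chi=1$ near the support of $H$, with an error $O(\ell)$. Part (a) follows from $\M_\ell^2+\mathsf R_\ell^2=1$ and $\M_\ell\M_{\ell'}=\M_\ell$, since commutators with $H$ are $O(\ell)$ on $L^2$.

For (b), let $\zeta$ be a Euclidean unit covector and $\pi=|\zeta\wedge G|+|\iota_\zeta G|$. We claim that
\begin{equation}\label{alg}
T_{\alpha\beta}[G]=\beta_0\zeta_\alpha\zeta_\beta+O(\pi|G|),\qquad \beta_0\ge0,\qquad\beta_0\met(\zeta,\zeta)=O(\pi|G|).
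\end{equation}
We have $\met(\zeta,\zeta)G=\iota_\zeta(\zeta\wedge G)+\zeta\wedge\iota_\zeta G=O(\pi)$. If $|\zeta_0|\le\frac12$, this gives $|G|\lesssim\pi$, and we take $\beta_0=0$. Otherwise $G=\zeta\wedge b+O(\pi)$, with $b=\iota_{\rd_t}G/\zeta_0$ spatial. Then $\met(\zeta,\zeta)b-\met(\zeta,b)\zeta=O(\pi)$. The time component shows that each of these two terms is $O(\pi)$. So \eqref{alg} holds with $\beta_0=2|b|^2$.

It follows that, for $0<\eta\le1$, the quadratic form $H\cdot T[G]+\eta|G|^2+C\eta^{-1}\pi^2$ is nonnegative. We replace $\pi^2$ by the comparable sum of squares and apply the sharp G\aa rding inequality for systems \cite{LN}. This gives
\[
\iint H\cdot T[G]\ge-\eta\|G\|_{L^2}^2-C\eta^{-1}\big(\|dG\|^2_{H^{-1}}+\|\delta G\|^2_{H^{-1}}+\|G\|_{H^{-1/2}}^2\big).
\]
Since $G$ has frequencies $\gtrsim\ell^{-1}$, the bracket is $O(\ell^{1/2})$ by \eqref{maxw}. Take $\eta=\ell^{1/4}$.
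\end{proof}

\section{No null concentration}\label{s:null}

In this section $t_*=0$ and we prove Theorem~\ref{t:null}. Define
\[
\DD(s)=\int_{s/100}^{100s}\Big(w(t)+\int_{1<y<5}\dd\,dx\Big)\frac{dt}t .
\]
By Proposition~\ref{p:mass}, \eqref{sqrtN} and \eqref{ext2}, at small times
\begin{equation}\label{DD}
\DD(s)\to0\ \text{ as }s\to0,\qquad\int_s^{e^Ns}\DD(s')\frac{ds'}{s'}\lesssim\sqrt N .
\end{equation}

\subsection{Small energy in boosted frames}

\begin{lemma}\label{l:patch}
There are $\max(v_*,\frac12)<\gamma_0<\gamma_1<1$ and finitely many balls
\[
U_i\Subset\{\tfrac14<t<4,\ \gamma_0<y<4\}
\]
covering $\{\frac12\le t\le2,\ \gamma_1\le y\le3\}$, each with an associated Lorentz frame, for which the following holds. For all small $s$, every smooth solution sufficiently close to $sA(s\,\cdot)$ is gauge equivalent on $U_i$ to a connection which is controlled in that frame.
\end{lemma}

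\begin{proof}
Let $(t_p,x_p)$ be a point of the set to be covered, and let $L_\pm=\rd_t\pm\frac{x_p}{|x_p|}\cdot\rd_x$. The constant vector $Z=\frac12(\kappa^{-1}L_++\kappa L_-)$ is unit and time-like. By \eqref{good} and \eqref{ext1}, the rescaled solution obeys
\[
\int_{\{t_p\}\times B_r(x_p)}T(Z,\rd_t)\,dx\lesssim\kappa+\kappa^{-1}\big((1-\gamma_0+r)^{1/2}+o(1)\big).
\]
Choose $\kappa$, and then $\gamma_0$ and $r$, so that this is below $\eps_0/4$. A small disc through $(t_p,x_p)$ orthogonal to $Z$ lies in the domain of dependence of this ball. The energy inequality for $Z$ bounds the energy of the disc, in the frame of $Z$, by $\eps_0$. Apply Theorem~\ref{t:small} in that frame, and take a finite subcover.
\end{proof}

We may assume that every $U_i$ meeting $\{y\ge\frac32\}$ lies in $\{y>\frac54\}$.

In the next three lemmas we work with a smooth solution at unit scale, in the controlled gauge of one ball $U$. We write $\DD$ for the rescaled value $\DD(1)$. Constants may depend on compact subsets of $U$. The quantities $y,L,V,\ff,\dd$ and $\M_\ell$ still refer to the original frame.

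\begin{lemma}\label{l:out}
For $G$ as in Lemma~\ref{l:pos}(b) and $0\le\chi\in C_c^\infty(U)$,
\[
\iint\chi\,\dd[G]\lesssim(\DD+\ell)^c .
\]
\end{lemma}

\begin{proof}
For $1<y<4$ we have $|W|^2\lesssim\dd$. Hence $W$ and $(y-1)_+F$ are $O(\DD^{1/2})$ in $L^2(U)$. The multiplier defining $G$ commutes with Lipschitz functions up to $O(\ell)$. So $\iota_VG$ and $(y-1)_+G$ are $O(\DD^{1/2}+\ell)$ in $L^2(\operatorname{supp}\chi)$.

Lemma~\ref{l:pos}(b) with $H=\pm\chi\met$ gives $\iint\chi\mathcal L[G]=O(\ell^{1/4})$. By \eqref{TV},
\[
\dd[G]\le2\big(T[G](V,\rd_t)+2(y-1)_+|G|^2\big),
\]
and the second expression in \eqref{TV} completes the proof.
\end{proof}

\subsection{Quantitative dispersion}

\begin{lemma}\label{l:disp}
For $U'\Subset U$ and $K\ge1$ we have $\veps_{5K}(U')\lesssim(\DD+K^{-1})^c$.
\end{lemma}

\begin{proof}
We may assume that $\DD+K^{-1}$ is small. We use the coordinates $(t,x)$ of the frame in which $A$ is controlled.

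\pfstep{Step 1: A bound at each time}
Choose $k_0\in[K/2,K]$ with $c_{k_0}\lesssim K^{-1/2}$. Let $\ell=2^{-k_0}$ and $G=F-\M_\ell F$. By \eqref{Fk}, the part of $G$ at spatial frequencies $\lesssim2^{k_0}$ is $O(c_{k_0})$ in $L^\infty L^2$, while $\M_\ell F$ has only such frequencies. So on each time slice, when tested against smooth compactly supported tensors,
\[
T[F]-T[\M_\ell F]=T[G]+O(c_{k_0}+\ell).
\]
Take $Y=\chi L$, where $0\le\chi\in C_c^\infty(U)$ equals $1$ near $\overline{U'}$. Apply the divergence theorem to $(T[F]-T[\M_\ell F])Y$ in $\{t<t_1\}$, and use the last part of Proposition~\ref{p:tri}.

In a null frame, every component of $T[G]$ except the one on the pair of incoming null vectors is $O(|G|\,\ff[G]^{1/2})$. That component does not occur in $T[G]\cdot\nabla Y$. Also $T[G](L,\rd_t)\sim\ff[G]$ in the present frame. Lemma~\ref{l:out} therefore gives
\[
\sup_{t_1}\int_{t=t_1}\chi\,\ff[G]\,dx\lesssim(\DD+K^{-1})^c .
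\]
Since $|\M_\ell F|\lesssim2^{2K}$, we conclude that
\begin{equation}\label{iL}
\|\iota_LF(t)\|_{L^2(B)}\lesssim\eta:=(\DD+K^{-1})^c
\end{equation}
for all balls $B$ of radius at most $2^{-2K}$ near $\overline{U'}$.

\pfstep{Step 2: Transport of a test function}
Rescale such a ball to the unit ball at time $0$. Let $\phi_0$ be a $\mathfrak g$-valued function supported in it, with $\|\phi_0\|_{L^\infty}+\|\nabla\phi_0\|_{L^2}\le1$. We claim that
\begin{equation}\label{test}
\Big|\int\la F_{\alpha\beta}(0),\phi_0\ra dx\Big|\lesssim\eta^{1/8}.
\end{equation}
Freeze the direction of $L$ at the center, and normalize it as $L_0=\rd_t+\omega\cdot\rd_x$. Solve $\D_{L_0}\phi=0$ with $\phi(0)=\phi_0$; this can be done in a gauge where $A$ is smooth. Then $|\phi|$ is transported along $L_0$. For $0\le t\le\eta^{-1/2}$, \eqref{iL} shows that $W^0=\iota_{L_0}F$ is $O(\eta)$ in $L^2(\operatorname{supp}\phi(t))$.

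Since $F_{0j}=W^0_j-\omega^kF_{kj}$, it suffices to prove \eqref{test} for spatial indices. We have
\[
\D_{L_0}\D_j\phi=[W^0_j,\phi],\qquad \D_{L_0}F_{jk}=\D_jW^0_k-\D_kW^0_j .
\]
The first identity gives $\|\D_x\phi(t)\|_{L^2}\lesssim1$ on our time interval, and hence $\|\phi(t)\|_{H^1}\lesssim1$. The second then shows that $\int\la F_{jk},\phi\ra dx$ varies by $O(\eta^{1/2})$.

On the other hand, split $F$ at frequency $2^N$. By the $L^2L^6$ bound in \eqref{Fk}, the time average of this integral is $O(2^{-N}+2^{5N/6}\eta^{1/4})$. Taking $2^N\sim\eta^{-1/8}$ proves \eqref{test}.

\pfstep{Step 3: The connection}
Return to the unit scale, and fix a point of $U'$. On its time slice, take a logarithmic cutoff $\psi$ equal to $1$ within distance $2^{-4K}$ of the point and supported within distance $2^{-3K}$. Thus $\|\nabla\psi\|_{L^4}\lesssim K^{-3/4}$.

We test $\psi F$ against bump functions, using \eqref{test} at scales below $2^{-2K}$ and H\"older's inequality at larger scales. This gives
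\[
\sup_k2^{-2k}\|P_k(\psi F)\|_{L^\infty}\lesssim\eta^{1/8}.
\]
The refined Sobolev inequality \cite[Theorem~1.43]{BCD} then yields $\|\psi F\|_{\dot W^{-1,4}}\lesssim\eta^{1/16}$.

Multiply the equations
\[
\operatorname{div}A_x=0,\qquad \rd_jA_k-\rd_kA_j=F_{jk}-[A_j,A_k],\qquad \rd_jA_0=\rd_tA_j-F_{0j}+[A_0,A_j]
\]
by $\psi$, and take the divergence of the last one. Since $\operatorname{div}(\psi\rd_tA_x)=\nabla\psi\cdot\rd_tA_x$, elliptic estimates and Sobolev embeddings give
\[
\|\psi A\|_{L^4}\lesssim\|\psi F\|_{\dot W^{-1,4}}+\|A\|_{L^4}\|\psi A\|_{L^4}+\|\nabla\psi\|_{L^4}.
\]
The middle term is absorbed. For $k\ge5K$, inserting $\psi$ changes $2^{-k}A_k$ and $2^{-2k}F_k$ at our point by $O(2^{-K})$. Bernstein's inequality completes the proof.
\end{proof}

\begin{lemma}\label{l:gauge}
Let $A,A'$ be controlled representatives on two overlapping balls $U,U'$, from the same or neighboring dyadic scales. For compact $\mathcal K\subset U\cap U'$ and $N\ge1$,
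\[
\int_0^{e^{-N}}\!\!\iint_{\mathcal K}\big|T[\M_\ell F]-T[\M_\ell F']\big|\,\frac{d\ell}\ell\lesssim(\DD+N^{-1})^c .
\]
Here $\DD$ is the sum of the values for the two scales.
\end{lemma}

\begin{proof}
On $U\cap U'$ we have $F=Ad(O)F'$ and $|\nabla O|\lesssim|A|+|A'|$. Let $\mathcal K'$ be a slightly larger compact convex set, and let $\mathcal M$ be the maximal function in $\R^5$ of functions restricted to $\mathcal K'$. Up to $O(\ell)$, the integrand at $z$ is bounded by
\[
\mathcal MF(z)\int_{\mathcal K'}|\varphi_\ell(z-z')|\,|O(z)-O(z')|\,|F(z')|\,dz' .
\]
We use the pointwise inequalities
\begin{gather*}
|O(z)-O(z')|\lesssim|z-z'|\big(\mathcal M\nabla O(z)+\mathcal M\nabla O(z')\big),\\
\int_0^{e^{-N}}|\varphi_\ell(h)|\,\frac{d\ell}\ell\lesssim|h|^{-5}\la e^Nh\ra^{-2}.
\end{gather*}
Suppose that $|\nabla O|\le b_1+b_2$. The Hardy--Littlewood--Sobolev and Young inequalities then bound our integral by a constant times $\|b_1\|_{L^5(\mathcal K')}+e^{-N}(1+\|b_2\|_{L^\infty})$.

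Let $K=N/100$. We split $A$, and likewise $A'$, at frequency $2^{5K}$ in its own frame. The low frequency part is $O(2^{5K})$ pointwise, and goes into $b_2$.

Interpolation gives $\|A_k\|_{L^4L^4}\lesssim2^{-k/4}c_k$. So $a^*=\sup_k2^{k/4}|A_k|$ is bounded in $L^4(\R^5)$. With $\veps=\veps_{5K}$ on a neighborhood of $\mathcal K'$,
\[
|A_{>5K}|\le\sum_k\min(\veps2^k,2^{-k/4}a^*)\lesssim\veps^{1/5}(a^*)^{4/5}.
\]
This is $O(\veps^{1/5})$ in $L^5$. Now apply Lemma~\ref{l:disp}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:null}}

Fix a small time $t_0$, a large number $N_0$, and $s_0\ll t_0$. We will let $s_0\to0$, then $N_0\to\infty$, and then $t_0\to0$. For each $s_0$ we replace $A$ on $[s_0/10^3,10^3t_0]$ by a smooth solution. We take it so close to $A$ that Lemma~\ref{l:patch} applies at all scales involved, and that all integrals of quadratic expressions in $F$ used below change by $o(1)$ as $s_0\to0$. The average bound in \eqref{DD} holds for it with a uniform constant.

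\pfstep{Step 1: The functional}
Take the dyadic dilates $U_\nu$ of the balls $U_i$, with controlled curvatures $F^\nu$. Let $\chi_\nu$ be a subordinate partition of unity on $\{\gamma_1\le y\le3\}$ which is invariant under dyadic dilations. Define
\[
T^\ell=\sum_\nu\chi_\nu\big(T[F^\nu]-T[\M_\ell F^\nu]\big).
\]
Choose $\Phi\in C_c^\infty((\gamma_1,3))$ which is convex on $(0,2)$ and has $\Phi(1)=1$. Put $\phi=t\Phi(y)$. This function is convex in $(t,x)$ on $\{y<2\}$. For any $G$, on the balls $U_\nu$,
\begin{equation}\label{dens}
T[G]^{0\beta}\rd_\beta\phi=\big(\Phi+(1-y)\Phi'\big)|G|^2-\Phi'\ff[G]=|G|^2+O(\dd[G]).
\end{equation}
Let $\vartheta_s(t)=\vartheta(t/s)$, where $\vartheta$ increases smoothly from $0$ to $1$ on $[1,2]$. Our functional is
\[
b(\ell,s)=\iint\vartheta_s'(t)\,(T^\ell)^{0\beta}\rd_\beta\phi\,dx\,dt .
\]
By Lemma~\ref{l:pos}(a), \eqref{dens} and Lemma~\ref{l:out}, it is almost increasing in $\ell$:
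\begin{equation}\label{inl}
b(\ell',s)\le b(\ell,s)+C\big(\DD'(s)+\ell/s\big)^c\qquad(2\ell'\le\ell\le s/100).
\end{equation}
Here $\DD'(s)$ is the sum of $\DD(2^{-j})$ over the dyadic scales within a fixed factor of $s$. It also obeys \eqref{DD}.

\pfstep{Step 2: Monotonicity in time}
Let $100\ell\le s_1\le s_2\le t_0$, and put $\tilde\vartheta=\vartheta_{s_1}-\vartheta_{s_2}\ge0$ and $Y=\tilde\vartheta\nabla\phi$. Then
\[
b(\ell,s_1)=b(\ell,s_2)-\iint\tilde\vartheta\,T^\ell\cdot\nabla^2\phi+\iint T^\ell\cdot\nabla Y .
\]
Split $\nabla^2\phi$ smoothly into a positive semidefinite part and a part supported in $\{y\ge\frac32\}$.

By Lemma~\ref{l:pos}, the first part contributes at least $-C(\ell/t)^{1/4}$ to the middle integral on each dyadic scale. The second part is $O(1/t)$, and it only meets balls on which $|F|^2\lesssim\dd$. Its contribution is therefore $O(\omega[s_1,s_2]+\ell/s_1)$, where $\omega[s_1,s_2]$ is the integral in \eqref{ext2} taken over $s_1/100<t<100s_2$.

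Since $T[F]$ is divergence free and $\sum\nabla\chi_\nu=0$ on the support of $Y$, the last integral equals
\[
\sum_\nu\iint\chi_\nu Y^\beta\rd^\alpha T_{\alpha\beta}[\M_\ell F^\nu]
+\sum_{\nu,\nu'}\iint\chi_{\nu'}\,\rd^\alpha\chi_\nu\,Y^\beta\big(T_{\alpha\beta}[\M_\ell F^\nu]-T_{\alpha\beta}[\M_\ell F^{\nu'}]\big).
\]
Let $e_j(\ell)$ be the supremum over $s_1,s_2$ of the sum of the absolute values of the terms with $U_\nu$ at scale $2^{-j}$. The first sum is estimated by Proposition~\ref{p:tri}, Lemma~\ref{l:disp} and $\sum c_k^2\lesssim1$. The second is estimated by Lemma~\ref{l:gauge}. We obtain
\begin{equation}\label{ej}
\int_0^{e^{-N}2^{-j}}e_j(\ell)\frac{d\ell}\ell\lesssim\big(\DD'(2^{-j})+N^{-1}\big)^c .
\end{equation}
Altogether,
\begin{equation}\label{ins}
b(\ell,s_1)\le b(\ell,s_2)+C(\ell/s_1)^{1/4}+C\omega[s_1,s_2]+\sum_{s_1/8\le2^{-j}\le8s_2}e_j(\ell).
\end{equation}

\pfstep{Step 3: Iteration}
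Let $N_i=2^iN_0$ and $\ell_0=e^{-N_0}s_0$. Suppose that we have chosen $s_i<t_0$ and $\ell_i\le e^{-N_i}s_i$.

If $e^{3N_i}s_i\ge t_0$, put $s_{i+1}=t_0$; this is the last step. Otherwise use \eqref{DD} to choose
\[
s_{i+1}\in[e^{2N_i}s_i,e^{3N_i}s_i]\qquad\text{with}\qquad\DD'(s_{i+1})\lesssim N_i^{-1/2}.
\]
In both cases there are $O(N_i)$ dyadic scales between $s_i$ and $s_{i+1}$. Average \eqref{ej} over $\ell\in[e^{-3N_i/4}s_i,e^{-N_i/2}s_i]$. By \eqref{DD} and H\"older's inequality, this interval contains some $\ell_{i+1}$ with
\[
\sum_{s_i/8\le2^{-j}\le8s_{i+1}}e_j(\ell_{i+1})\lesssim\frac1{N_i}\sum_j\big(\DD'(2^{-j})+N_i^{-1}\big)^c\lesssim N_i^{-c/2}.
\]
Unless this is the last step, we have $\ell_{i+1}\le e^{-N_{i+1}}s_{i+1}$, so the construction continues.

Apply \eqref{inl} at time $s_i$, and then \eqref{ins}. With a smaller $c$,
\[
b(\ell_i,s_i)\le b(\ell_{i+1},s_{i+1})+C\big(\DD'(s_i)^c+N_i^{-c}+\omega[s_i,s_{i+1}]\big).
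\]
These errors are summable. We conclude that
\begin{equation}\label{final}
b(e^{-N_0}s_0,s_0)\le\sup_{\ell\le e^{-N_0/2}t_0}b(\ell,t_0)+C\big(\DD'(s_0)^c+N_0^{-c}+\omega(100t_0)\big).
\end{equation}

\pfstep{Step 4: Conclusion}
At the fixed scale $t_0$, the gauge transformations taking our smooth approximations to their controlled representatives are bounded in $W^{1,4}$. The curvatures of the approximations converge in $L^2$. So the corresponding $F^\nu$ are precompact in $L^2(U_\nu)$ as $s_0\to0$. Hence the supremum in \eqref{final} tends to zero as $s_0\to0$ and then $N_0\to\infty$.

At the scale $s_0$, \eqref{gap}, \eqref{good} and \eqref{ext1} give $\int_{\gamma_0<y<4}\dd\,dx\to0$. In particular the rescaled curvature tends to zero in $L^1(U_i)$. So the terms $T[\M_\ell F^\nu]$ contribute $o(1)+O(e^{-N_0})$ to the left side of \eqref{final}. By \eqref{dens}, that side equals
\[
\int\vartheta'_{s_0}(t)\int_{\gamma_1<y<1}|F|^2dx\,dt+o(1)+O(e^{-N_0}).
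\]
Taking the limits in the stated order shows that this average tends to zero as $s_0\to0$.

Finally, let $\psi(y)$ equal $1$ for $y\le\gamma_0$ and $0$ for $y\ge\gamma_1$. By \eqref{gap}, the derivative of $\int\psi|F|^2dx$ in $\log t$ tends to zero. The energy in $S_t$ converges. So the oscillation of $\int_{S_t}(1-\psi)|F|^2dx$ over $[s,2s]$ tends to zero. We have shown that a weighted average of this quantity over $[s,2s]$ tends to zero, so the quantity itself does. Together with \eqref{gap}, this proves the theorem. \qed

\section{Proof of the Resolution Theorem and of resolution at all times}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{t:res}]
Take $M$ and $\mathcal B$ from Proposition~\ref{p:mass}. Proposition~\ref{p:dec} gives the decomposition, with $R_n\to0$ in $L^2(y<\gamma)$ for all $\gamma<1$. This proves (b).

If $t_*=0$, fix $\gamma\in(v_*,1)$. In $\{\gamma<y<1\}$, the curvature tends to zero in $L^2$ by Theorem~\ref{t:null}, and so does each rescaled soliton. This proves the first claim of (a). The energy identity follows from the orthogonality of the parameters.
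\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:all}]
We show that every sequence $t_n\to t_*$ is resolving.

\pfstep{Step 1: The bubbles are instantons}
Consider any decomposition along a resolving sequence. In case (i) there is at most one bubble, and it is an instanton by Theorem~\ref{t:ell}(c).

In case (ii), choose the sign so that $\pm\ch=|\ch|$. The density $|F|^2\mp q$ is nonnegative, and its integral is $E-|\ch|<2\Egs$. Each bubble contributes at least $\E(Q)\mp\ch(Q)$ to this integral. For a non-instanton, this number is at least $2\Egs$ by Theorem~\ref{t:ell}(c). For an instanton of the opposite sign it equals $2\E(Q)\ge2\Egs$. So all bubbles are instantons with $\pm\ch(Q)>0$.

\pfstep{Step 2: Saturation of the Bogomol'nyi bound}
Choose a resolving sequence $s_n\in[t_n/2,t_n]$, and pass to a subsequence with a decomposition. We have $|q|\lesssim|F|\,\ff^{1/2}$. So by \eqref{good}, the integral of $|q|$ over $\{\gamma<y<1\}$ is asymptotically $O((1-\gamma)^{1/4})$ at all times. By Step 1 we may assume that $\int_{S_{s_n}}q\,dx\to\pm M$ for a fixed sign.

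The form $\la F\wedge F\ra$ is closed, and its restriction to $|x|=t$ is $O(\ff)$. Hence also $\int_{S_{t_n}}q\,dx\to\pm M$. Furthermore, \eqref{mon} and $\overline m\to M$ give
\[
\limsup_n m_\kappa(t_n)\le M+C\kappa^{1/2}.
\]
Let $\mathfrak k=T(X,\rd_t)\mp q$. Letting $\kappa\to0$, we obtain
\begin{equation}\label{kk}
\limsup_n\int_{y<\gamma}\mathfrak k(t_n)\,dx\lesssim(1-\gamma)^{1/4}.
\end{equation}

The density $\mathfrak k$ is the time component of a vector, formed from $T(X,\cdot)$ and the dual of $\la F\wedge F\ra$. Work in the rest frame of $X$, with electric field $e$ and magnetic $2$-form $B$. Let $B'$ be the self-dual or anti-self-dual part of $B$, according to the sign. Then the vector has time component $|e|^2+2|B'|^2$, and its spatial part has length $4|\iota_eB'|=2\sqrt2\,|e||B'|$. So it is future causal. It follows that $\mathfrak k\ge0$, and
\[
\mathfrak k\gtrsim_\gamma|W|^2+|f'|^2\qquad\text{for }y<\gamma,
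\]
where $f'$ is the corresponding part of $f$ with respect to $g$. Here we used that projection along $X$ identifies $g$ with the metric of $X^\perp$.

The left side of \eqref{kk} is nondecreasing in $\gamma$, so it vanishes for every $\gamma<1$. Thus $W(t_n)$ and $f'(t_n)$ tend to zero in $L^2(y<\gamma)$. By the Bianchi identity,
\[
\int\la f,d_a\phi\ra_g\,d\mathrm{vol}_g=2\int\la f',d_a\phi\ra_g\,d\mathrm{vol}_g .
\]
Therefore $\mathcal P_\gamma(t_n)\to0$. This applies to a subsequence of any sequence, so every sequence is resolving. The proof of Theorem~\ref{t:res} now works with $\mathcal B=\emptyset$, and Step 1 identifies the bubbles.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCD} H.~Bahouri, J.-Y.~Chemin and R.~Danchin, \emph{Fourier analysis and nonlinear partial differential equations}, Springer, 2011.
\bibitem{CHS1} X.~Chen, J.~Holmer and S.~Shen, \emph{Conformal soliton resolution for the 3D energy-critical wave equation: elliptic and geometric equivalences}, arXiv:2612.11685.
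\bibitem{CHS2} X.~Chen, J.~Holmer and S.~Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.
\bibitem{Con} C.~Conley, \emph{Isolated invariant sets and the Morse index}, CBMS 38, Amer. Math. Soc., 1978.
\bibitem{CET} P.~Constantin, W.~E and E.~Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994).
\bibitem{DJKM1} T.~Duyckaerts, H.~Jia, C.~Kenig and F.~Merle, \emph{Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. 27 (2017).
\bibitem{DJKM2} T.~Duyckaerts, H.~Jia, C.~Kenig and F.~Merle, \emph{Universality of blow up profile for small blow up solutions to the energy critical wave map equation}, Int. Math. Res. Not. (2018); arXiv:1612.04927.
\bibitem{FM} P.~Feehan and M.~Maridakis, \emph{\L ojasiewicz--Simon gradient inequalities for coupled Yang--Mills energy functionals}, Mem. Amer. Math. Soc. 267 (2020).
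\bibitem{Gr} R.~Grinis, \emph{Quantization of time-like energy for wave maps into spheres}, Comm. Math. Phys. 352 (2017); arXiv:1601.07452.
\bibitem{GKS} M.~Gursky, C.~Kelleher and J.~Streets, \emph{A conformally invariant gap theorem in Yang--Mills theory}, Comm. Math. Phys. 361 (2018); arXiv:1708.01157.
\bibitem{JL} J.~Jendrej and A.~Lawrie, \emph{Soliton resolution for energy-critical wave maps in the equivariant case}, J. Amer. Math. Soc. 38 (2025).
\bibitem{KST} J.~Krieger, W.~Schlag and D.~Tataru, \emph{Renormalization and blow up for the critical Yang--Mills problem}, Adv. Math. 221 (2009).
\bibitem{KT} J.~Krieger and D.~Tataru, \emph{Global well-posedness for the Yang--Mills equation in $4+1$ dimensions. Small energy}, Ann. of Math. 185 (2017); arXiv:1509.00751.
\bibitem{LO} A.~Lawrie and S.-J.~Oh, \emph{A refined threshold theorem for $(1+2)$-dimensional wave maps into surfaces}, Comm. Math. Phys. 342 (2016).
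\bibitem{LN} P.~Lax and L.~Nirenberg, \emph{On stability for difference schemes; a sharp form of G\aa rding's inequality}, Comm. Pure Appl. Math. 19 (1966).
\bibitem{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, Amer. Math. Soc., 2004.
\bibitem{OT3} S.-J.~Oh and D.~Tataru, \emph{The hyperbolic Yang--Mills equation for connections in an arbitrary topological class}, Comm. Math. Phys. 365 (2019); arXiv:1709.08604.
\bibitem{OT4} S.-J.~Oh and D.~Tataru, \emph{The threshold conjecture for the energy critical hyperbolic Yang--Mills equation}, Ann. of Math. 194 (2021); arXiv:1709.08606.
\bibitem{RR} P.~Rapha\"el and I.~Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}, Publ. Math. IH\'ES 115 (2012).
\bibitem{ST} J.~Sterbenz and D.~Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. 298 (2010).
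\bibitem{Tao} T.~Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001).
\bibitem{Tau} C.~Taubes, \emph{Path-connected Yang--Mills moduli spaces}, J. Differential Geom. 19 (1984).
\bibitem{U1} K.~Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982).
\bibitem{U2} K.~Uhlenbeck, \emph{Removable singularities in Yang--Mills fields}, Comm. Math. Phys. 83 (1982).
\end{thebibliography}
\end{document}
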